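# An Evans–Krylov theorem for stochastic PDEs with nonlinear gradient noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global classical solvability of $du=F(x,Du,D^2u)\,dt+H^k(x,Du)\circ dW^k$ when $F$ is uniformly elliptic and concave. The Hamiltonians $H^k$ may be nonconvex, may depend on $x$, and need not be small. Every bounded Lipschitz initial value generates a unique solution which, almost surely, is of class $C^{2+\alpha}$ at all positive times. The main step is a Hölder estimate for the gradient. It follows that the pathwise viscosity solutions of Lions and Souganidis are classical for such operators, and that bounded Lipschitz graphs moving by stochastic mean curvature flow never become singular.

*MSC:* 60H15, 35K55, 35B65. *Keywords:* fully nonlinear SPDE, Evans–Krylov theorem, Hölder space, stochastic characteristics.

## 1. Introduction

We study the Cauchy problem
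$$
\begin{cases}du=F(x,Du,D^2u)\,dt+H^k(x,Du)\circ dW^k_t,&(t,x)\in(0,T]\times\mathbb R^n,\\ u(0,x)=u_0(x),&x\in\mathbb R^n.\end{cases}\tag{1.1}
$$
The process $W$ is a $d$-dimensional Brownian motion with its augmented filtration, $\circ$ denotes the Stratonovich differential, and repeated indices are summed. The operator $F$ is uniformly elliptic and concave in $D^2u$. We ask whether the solution is twice differentiable in $x$ at every positive time. Without noise, this is the theorem of Evans [7] and Krylov [13].

Equations of the form (1.1) were introduced by Lions and Souganidis [17, 18], with applications to pathwise stochastic control and random fronts; see [22]. Their viscosity theory gives continuous solutions for Hamiltonians independent of $x$. Second-order equations with $x$-dependent Hamiltonians are treated by Caruana, Friz and Oberhauser [4] when $H$ is linear in the gradient, and by Friz, Gassiat, Lions and Souganidis [9] for one quadratic Hamiltonian. Seeger [21] obtains existence for general $H$ whenever a comparison principle holds.

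Less is known about regularity. If $H$ is affine in the gradient, a stochastic flow removes the noise and deterministic theory applies. For nonlinear $H$, characteristics cross, and the classical solutions of Buckdahn, Keller, Ma and Zhang [1] are local in time. Gassiat and Gess [12] bound $D^2u$ for $H=|p|^2/2$, but their bounds may become infinite at random times. For stochastic mean curvature flow of graphs, Dabrock, Hofmanová and Röger [5] construct solutions with square integrable second derivatives. To our knowledge, global classical solvability was open even for $du=\Delta u\,dt+H(Du)\circ dW$ with $n\ge2$.

The obstacle is scaling. Under $u\mapsto r^{-1}u(r^2t,rx)$, the noise keeps the same strength as the second-order term. Along a fixed Brownian path it is even stronger, since $\sup_t r^{-1}|W_t-W_{t-r^2}|\to\infty$ as $r\to0$.

We state one estimate (Theorem 4.1) in spaces modeled on those of Tang and Wei [23], who built a Hölder theory for linear and semilinear backward SPDEs; see Mikulevicius [20] and Du and Liu [6] for linear forward equations. They treat the unknown as a deterministic function with values in a Banach space of random objects, so that the average in $\omega$ is taken before the supremum over points. For (1.1), this order makes the noise equally strong at all scales. We prove that $Du$ is Hölder continuous with values in an $L^q(\Omega)$-type space, and that the product of $q$ and the Hölder exponent can be made arbitrarily large. This excludes exceptional times, and freezing the coefficients then controls $D^2u$.

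We first treat a piecewise linear driving path and prove that the oscillation of $Du$ decreases at every scale where the path is not too large. This lemma is the main new ingredient. It draws on stochastic characteristics [15], convex functions of the gradient [16], Evans's bound for $\int|D^2u|^2$ along the linearized flow [8], and Caffarelli's shrinking balls [2]. Counting the good scales of a Brownian path goes back to Krylov [14]. The outcome is existence, uniqueness and $C^{2+\alpha}$ regularity for (1.1) (Theorem 4.4). For space-invariant coefficients, $H$ may have any growth and the $C^{2+\alpha}$ norm has all moments (Theorem 5.1).

Section 2 fixes the spaces and assumptions and collects auxiliary estimates. Section 3 treats piecewise linear paths, and Section 4 treats Brownian motion. Section 5 covers space-invariant equations and mean curvature flow.

## 2. Preliminaries

### 2.1. Notation and Hölder spaces

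Write $\langle p\rangle=(1+|p|^2)^{1/2}$ and $a:X=a^{ij}X_{ij}$. The symbols $|\cdot|_0$, $[\cdot]_\alpha$ and $|\cdot|_{k+\alpha}$ denote the supremum norm and the usual Hölder seminorms and norms on $\mathbb R^n$. We use the standard interpolation inequalities, in particular
$$
|Df|_0^2\le C|f|_0|D^2f|_0,\qquad |D^2f|_0\le C\big(\ell^\alpha[D^2f]_\alpha+\ell^{\beta-1}[Df]_\beta\big),\quad \ell>0.\tag{2.1}
$$

For a Banach space $\mathscr Y$, the space $C^{k+\alpha}(\mathbb R^n;\mathscr Y)$ is defined in the same way, using the norm of $\mathscr Y$. For a $\mathscr Y$-valued function $U$ of $(t,x)$, put
$$
[U]_{\alpha,\mathscr Y}=\sup\frac{\|U(t,x)-U(s,y)\|_{\mathscr Y}}{(|t-s|^{1/2}+|x-y|)^\alpha}.
$$
The space $\mathscr Y^q$ consists of families $(f_i)$ of random vectors over a fixed countable index set, with norm $\|\sup_i|f_i|\|_{L^q(\Omega)}$. The space $\mathscr S^q[s,T]$ consists of continuous adapted processes, with norm $\|\sup_{s\le t\le T}|f_t|\|_{L^q(\Omega)}$.

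Constants may always depend on $n,d,T$ and the constants in the following assumptions.

### 2.2. The equation

**Assumption 2.1.** The function $F(x,p,X)$ is locally Lipschitz, and concave in the symmetric matrix $X$. There are $\lambda,\Lambda>0$ such that, almost everywhere,
$$
\lambda\,\mathrm{Id}\le F_X\le\Lambda\,\mathrm{Id},\qquad |F|+|F_x|+\langle p\rangle|F_p|\le\Lambda(\langle p\rangle+|X|).
$$

**Assumption 2.2.** Each $H^k$ is smooth, and $|D_x^iD_p^jH^k|\le\Lambda_{ij}\langle p\rangle^{1-j}$ for all $i,j\ge0$.

Examples are uniformly elliptic Bellman operators with uniformly bounded and Lipschitz coefficients, and $H^k=c^k(x)\langle p\rangle+b^k(x)\cdot p+f^k(x)$ with $C_b^\infty$ coefficients. Convex operators are covered by replacing $u$ with $-u$.

The exponent $\alpha=\alpha(n,\lambda,\Lambda)$ is fixed in Section 2.4. For a function $u$, put
$$
g^k=H^k(x,Du),\qquad g^{kj}=H_p^k(x,Du)\cdot\big(H_x^j(x,Du)+D^2u\,H_p^j(x,Du)\big).
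$$

**Definition 2.1.** An adapted random field $u$ is a *classical solution* of (1.1) if the following hold.

1. Almost surely, $u\in C([0,T];C_b(\mathbb R^n))$, $u(0)=u_0$, and $\sup_{s\le t\le T}|u(t)|_{2+\alpha}<\infty$ for every $s>0$.
2. For all $x$ and $0<s<t\le T$, almost surely,
$$
u(t,x)=u(s,x)+\int_s^t\Big[F(x,Du,D^2u)+\tfrac12g^{kk}\Big]dr+\int_s^tg^k\,dW^k_r.\tag{2.2}
$$

### 2.3. Estimates on the path and the characteristics

Let $w$ be $W$ or a continuous piecewise linear path. Put $w_{st}=w_t-w_s$ and $\mathbf w^{jk}_{st}=\int_s^tw^j_{sr}\circ dw^k_r$, and let $A_{st}$ be the antisymmetric part of $\mathbf w_{st}$. For an interval $I\subset[0,T]$ with $|I|\le1$, define
$$
\mathcal N(I)=1+\sup_{s<t\text{ in }I}\frac{|w_{st}|}{|I|^{1/10}(t-s)^{2/5}}+\sup_{s<t\text{ in }I}\frac{|A_{st}|}{|I|^{1/5}(t-s)^{4/5}},
$$
$$
\varepsilon(I)=|I|^{1/2}\mathcal N(I),\qquad R_\gamma=1+\sup_I|I|^\gamma\mathcal N(I).
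$$
Then $\varepsilon(I)$ increases with $I$, and
$$
|I|^{1/2}\le\varepsilon(I)\le R_\gamma|I|^{1/2-\gamma}.\tag{2.3}
$$

Let $W^m$ be the linear interpolation of $W$ at the points $iT2^{-m}$, and let $\mathcal D_m$ be the $\sigma$-field it generates. Quantities associated with $W^m$ carry the superscript $m$. We quote two facts; see [11, Chapter 13] and [10, Chapter 3].

* The Carnot–Carathéodory norm $\mathsf d(s,t)$ of the lifted increment of $W$ is continuous, subadditive, and comparable to $|W_{st}|+|A_{st}|^{1/2}$. For $\kappa<1/2$, the variable $\sup\mathsf d(s,t)/(t-s)^\kappa$ has a Gaussian tail.
* We have $(W^m_{st},A^m_{st})=E[(W_{st},A_{st})\mid\mathcal D_m]$. Almost surely, the lift of $W^m$ converges to that of $W$ in the $\kappa$-Hölder rough path metric for $1/3<\kappa<1/2$.

**Lemma 2.1.** (i) For $\gamma>0$, the variable $R^*_\gamma=\sup_mR^m_\gamma$ has all moments.

(ii) There are $c_0,C_0>0$, depending only on $d$, with the following property. If $0<\theta\le1/2$, $0<r_0^2\le t\wedge1$, $r_j=\theta^jr_0$ and $I_j=[t-r_j^2,t]$, then
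$$
E\sup_m\exp\Big(c_0\sum_{j<J}\mathcal N^m(I_j)\Big)\le C_0^J,\qquad J\ge1.
$$

*Proof.* Since $\mathcal N(I)$ is convex in $(w,A)$, we have $\mathcal N^m(I)\le E[\mathcal N(I)\mid\mathcal D_m]$. By the inequalities of Jensen and Doob, it suffices to treat $W$ itself, with $2c_0$ in place of $c_0$. Part (i) then follows from the first fact, with $\kappa>2/5$ and $1-2\kappa\le\gamma$.

For (ii), let $\chi_i$ be the supremum of $r_i^{-1/5}\mathsf d(s,s')/(s'-s)^{2/5}$ over $s<s'$ in $I_i\setminus I_{i+1}$. These variables are independent. By scaling, $Ee^{c\chi_i^2}\le C$, with $c,C$ independent of $\theta$. Subadditivity and the Cauchy–Schwarz inequality give
$$
\mathcal N(I_j)\le C+C\sum_{i\ge j}2^{-(i-j)/5}\chi_i^2.
$$
Thus $\sum_{j<J}\mathcal N(I_j)\le CJ+C\sum_ib_i\chi_i^2$, where $0\le b_i\le1$ and $\sum_ib_i\le CJ$. Now use independence and $Ee^{cb_i\chi_i^2}\le C^{b_i}$. ∎

On the space of points $\zeta=(x,z,p)\in\mathbb R^{2n+1}$, consider the vector fields
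$$
V_k=(-H^k_p,\ H^k-p\cdot H^k_p,\ H^k_x).
$$
For piecewise linear $w$, let $\Phi_{s,t}=(\Phi^x,\Phi^z,\Phi^p)$ be the flow of $\dot\zeta=\dot w^kV_k(\zeta)$ from time $s$ to time $t$, in either order. It commutes with translations in $z$. It also preserves the form $dz-p\cdot dx$, whose Lie derivative along $V_k$ is $dH^k-H^k_p\cdot dp-H^k_x\cdot dx=0$.

**Lemma 2.2.** There is $\varepsilon_0>0$ such that, if $\varepsilon=\varepsilon(I)\le\varepsilon_0$, $s,t\in I$ and $i+j\le2$, then
$$
|D_x^iD_p^j(\Phi^x_{s,t}-x)|\le C\varepsilon\langle p\rangle^{-j},\qquad |D_x^iD_p^j(\Phi^z_{s,t}-z,\Phi^p_{s,t}-p)|\le C\varepsilon\langle p\rangle^{1-j},
$$
$$
|\Phi_{s,t}(\zeta)-\zeta-w^k_{st}V_k(\zeta)|\le C\varepsilon^2\langle p\rangle.\tag{2.4}
$$
Almost surely, whenever $\sup_m\varepsilon^m(I)\le\varepsilon_0$, the flows $\Phi^m_{s,t}$ converge with two derivatives, locally uniformly in $\zeta$ and uniformly in $s,t\in I$.

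*Proof.* Up to a constant, $\varepsilon(I)$ dominates the homogeneous $5/2$-variation norm of the lifted path on $I$. For vector fields in $C_b^\infty$ and $\varepsilon\le1$, the standard flow estimates [11, Chapters 10 and 11] give
$$
|\Phi_{s,t}-\mathrm{id}|_2\le C\varepsilon,\qquad |\Phi_{s,t}-\mathrm{id}-w^k_{st}V_k|_0\le C\varepsilon^2,
$$
and the flow and its derivatives depend continuously on the rough path.

Near a point $(x_0,z_0,p_0)$, divide $(z,p)$ by $\langle p_0\rangle$. By Assumption 2.2, the rescaled fields have uniform $C^\infty$ bounds on the ball of radius $1/2$ about that point. Cut them off in this ball. For small $\varepsilon_0$, trajectories starting near the center are unaffected by the cutoff. Scaling back proves the lemma. ∎

### 2.4. Two lemmas on nondegenerate operators

**Lemma 2.3.** Let $\mathcal M$ be a continuous martingale in $\mathbb R^n$ starting at $0$, with quadratic covariation $2a\,d\tau$, where $\lambda\,\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}$. Given $L,\eta>0$, there is $\pi>0$ such that, for $\ell\le r^2$ and $|v|\le L/r$, the event
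$$
\{|\mathcal M_\tau-\tau v|<\eta r\text{ for all }\tau\le\ell\}
$$
has probability at least $\pi$.

*Proof.* Scale to $r=1$, and put $f(y)=(\eta^2-|y|^2)_+$. Then
$$
a:D^2(f^3)-v\cdot D(f^3)\ge24\lambda f|y|^2-Cf^2\ge-C'f^3.
$$
Hence $e^{C'\tau}f^3(\mathcal M_\tau-\tau v)$, stopped when it first vanishes, is a submartingale. We may take $\pi=e^{-C'}$. ∎

Let $\mathcal C_\rho=(-\rho^2,0]\times B_\rho$, and let $G(X)$ be concave with $\lambda\,\mathrm{Id}\le G_X\le\Lambda\,\mathrm{Id}$. We use the Evans–Krylov theorem in the following form [13, 24]. The equation $v_t=G(D^2v)$ in $\mathcal C_1$ has a classical solution for any continuous parabolic boundary data. Its parabolic $C^{2+\bar\alpha}$ norm on $\mathcal C_{1/2}$ is at most $C(\sup|v|+|G(0)|)$, where $\bar\alpha=\bar\alpha(n,\lambda,\Lambda)>0$. We fix
$$
\alpha=\min\{\bar\alpha/2,1/4\}.
$$
The next lemma is the perturbation argument of Caffarelli [3].

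**Lemma 2.4.** Let $v$ be continuous on $\overline{\mathcal C_1}$, of class $C^2$ in space and piecewise $C^1$ in time. Suppose that $|v|\le1$, $|G(0)|\le1$, and $|v_t-G(D^2v)|\le\rho^\alpha$ on $\mathcal C_\rho$ for every $\rho\le1$. Then, on each $B_\rho$, the function $v(0,\cdot)$ is within $C\rho^{2+\alpha}$ of a quadratic polynomial.

*Proof.* Let $\mathcal E(\rho)=\inf_\Pi\sup_{\mathcal C_\rho}|v-\Pi|$, where $\Pi$ runs over polynomials of parabolic degree at most two with $\Pi_t=G(D^2\Pi)$. Then $\mathcal E(1)\le2$.

Solve $\bar v_t=G(D^2\bar v)$ in $\mathcal C_\rho$ with the boundary values of $v$. Comparison gives $|v-\bar v|\le\rho^{2+\alpha}$. The function $\bar v-\Pi$ solves an equation of the same type whose operator vanishes at $0$. Applying the theorem to it and taking its Taylor polynomial at the origin, we obtain
$$
\mathcal E(\vartheta\rho)\le C\vartheta^{2+\bar\alpha}\mathcal E(\rho)+C\rho^{2+\alpha},\qquad\vartheta\le1/2.
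$$
Fix a small $\vartheta$ and iterate. ∎

## 3. Equations driven by a piecewise linear path

In this section $w$ is piecewise linear, and we consider
$$
u_t=F(x,Du,D^2u)+\dot w^kH^k(x,Du).\tag{3.1}
$$
Besides Assumptions 2.1 and 2.2, we suppose that $F$ is smooth, with each derivative bounded when $(p,X)$ is bounded. A *smooth solution* on $[0,T']$, $T'\le T$, is one whose spatial derivatives of all orders are bounded and continuous. None of the estimates below depends on these extra bounds or on $\dot w$.

### 3.1. Representation along the characteristics

Let $u$ be a smooth solution. Evaluating the coefficients along $u$, put
$$
a=F_X,\qquad b=F_p+\dot w^kH^k_p,\qquad \mathcal L=\partial_t-a:D^2-b\cdot D,\qquad\Gamma=(x,u,Du).
$$
Equation (3.1) and its spatial derivative give
$$
\mathcal L\Gamma=\dot w^kV_k(\Gamma)+e,\qquad e=(-F_p,\ F-a:D^2u-Du\cdot F_p,\ F_x).\tag{3.2}
$$
If $\varphi(t,\zeta)$ is a smooth function of $\Phi_{t,s}(\zeta)$, with $s$ fixed, then $\varphi_t+\dot w^kV_k\cdot\nabla\varphi=0$. Therefore
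$$
\mathcal L[\varphi(t,\Gamma)]=\nabla\varphi\cdot e-a^{ij}\nabla^2\varphi(\partial_i\Gamma,\partial_j\Gamma).\tag{3.3}
$$
The derivative $\dot w$ does not occur on the right.

**Lemma 3.1.** We have $|Du|\le K$, where $K$ depends only on upper bounds for $|Du(0)|_0$ and $R_{1/4}$.

*Proof.* Take an interval $I$ with left endpoint $s$, and put $\varphi=\langle\Phi^p_{t,s}\rangle^2$. If $\varepsilon(I)$ is below a fixed constant, Lemma 2.2 gives $\frac12\langle p\rangle^2\le\varphi\le2\langle p\rangle^2$ and
$$
\varphi_{pp}\ge\mathrm{Id},\qquad|\varphi_x|+|\varphi_{xx}|\le C\langle p\rangle^2,\qquad|\varphi_p|+|\varphi_{xp}|\le C\langle p\rangle.
$$
By (3.3) and Assumption 2.1,
$$
\mathcal L[\varphi(t,\Gamma)]\le C\langle Du\rangle(\langle Du\rangle+|D^2u|)-\lambda|D^2u|^2\le C\varphi(t,\Gamma).
$$
The maximum principle shows that $|\langle Du\rangle|_0$ grows by at most a fixed factor on $I$. By (2.3), at most $CR_{1/4}^4$ such intervals cover $[0,T']$. ∎

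For the rest of the section, $K\ge1$ is any bound for $|Du|$, and constants may depend on $K$. Put $h=1+|D^2u|$. For $s,t\in I$ and $\varepsilon=\varepsilon(I)\le\varepsilon_0$, define
$$
\hat\Gamma=(Y,Z,P)(t,x)=\Phi_{t,s}(\Gamma(t,x)).\tag{3.4}
$$
Since $|e|+|D\Gamma|\le Ch$, Lemma 2.2 and (3.3) yield
$$
|\hat\Gamma-\Gamma|\le C\varepsilon,\qquad|D\hat\Gamma-D\Gamma|\le C\varepsilon h,\qquad|\mathcal L\hat\Gamma|\le C(h+\varepsilon h^2).\tag{3.5}
$$
In particular $|Y-x|\le C_*\varepsilon$, where $C_*$ is independent of $K$.

Fix $(t_1,x_1)$ with $t_1\in I$ and $t_1>s$. On an auxiliary probability space, with Brownian motion $\tilde W$ and expectation $\tilde E$, solve
$$
d\xi_\tau=b(t_1-\tau,\xi_\tau)\,d\tau+d\mathcal M_\tau,\qquad d\mathcal M_\tau=\sqrt{2a(t_1-\tau,\xi_\tau)}\,d\tilde W_\tau,
$$
for $0\le\tau\le t_1-s$, with $\xi_0=x_1$ and $\mathcal M_0=0$. For a function $f(t,x)$, write $f_\tau=f(t_1-\tau,\xi_\tau)$. Itô's formula reads $df_\tau=-\mathcal Lf\,d\tau+Df\,d\mathcal M_\tau$.

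**Lemma 3.2.** There is $\varepsilon_1\in(0,\varepsilon_0]$ such that the following holds when $\varepsilon\le\varepsilon_1$. Let $\tau^*\le t_1-s$ be a stopping time, let $|c|\le K$, and put $\mathcal H^2=\tilde E\int_0^{\tau^*}h_\tau^2\,d\tau$. Then
$$
\tfrac\lambda2\mathcal H^2\le\tilde E|P_{\tau^*}-c|^2-|P_0-c|^2+C|I|,\tag{3.6}
$$
$$
\tilde E\sup_{\tau\le\tau^*}\Big|\hat\Gamma_\tau-\hat\Gamma_0-\int_0^\tau D\Gamma\,d\mathcal M\Big|\le C\varepsilon\mathcal H.\tag{3.7}
$$
Moreover,
$$
|u(t_1)-u(s)|_0\le C\varepsilon.\tag{3.8}
$$

*Proof.* For small $\varepsilon$, (3.5) gives $|DP|\ge\frac34h-1$, so $|DP|^2\ge\frac12h^2-C$. Hence
$$
\mathcal L|P-c|^2\le C(h+\varepsilon h^2)-2\lambda|DP|^2\le C-\tfrac\lambda2h^2.
$$
Itô's formula proves (3.6). In particular $\mathcal H\le C$.

By (3.5) and the Burkholder–Davis–Gundy inequality, the left side of (3.7) is at most $C(|I|^{1/2}\mathcal H+\varepsilon\mathcal H^2+\varepsilon\mathcal H)$. This proves (3.7).

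Finally take $\tau^*=t_1-s$. The first two components of $D\Gamma$ are bounded, so $\tilde E|(Y,Z)_{\tau^*}-(Y,Z)_0|\le C\varepsilon$. Here $(Y,Z)_{\tau^*}=(\xi_{\tau^*},u(s,\xi_{\tau^*}))$, while $(Y,Z)_0$ is within $C\varepsilon$ of $(x_1,u(t_1,x_1))$. Since $|Du|\le K$, (3.8) follows. ∎

### 3.2. Oscillation of the gradient

Let $C_1=2C_*+4$. Given $N\ge1$, put
$$
\theta=(C_1N)^{-1},\qquad Q_r=Q_r(t_0,x_0)=[t_0-r^2,t_0]\times\overline B_{r/\theta}(x_0).
$$
Let $\operatorname{rad}Q$ denote the radius of the smallest closed ball containing $Du(Q)$.

**Lemma 3.3.** There is $\delta=\delta(K,N)\in(0,1/8]$ such that, if $r^2\le t_0\wedge1$ and $\mathcal N([t_0-r^2,t_0])\le N$, then
$$
\operatorname{rad}Q_{\theta r}\le\max\{(1-\delta/4)\operatorname{rad}Q_r,\ r/\delta\}.
$$

*Proof.* Let $\overline B_\varrho(c)$ be the smallest ball containing $Du(Q_r)$, so that $\varrho,|c|\le K$. We may assume $r\le\delta\varrho$. Put $s=t_0-r^2$ and $I=[s,t_0]$. For small $\delta$,
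$$
\varepsilon\le Nr\le N\delta\varrho\le\varepsilon_1.
$$
In this proof, $C$ may depend on $N$ but not on $\delta$.

*Step 1.* Suppose that $(t_1,x_1)\in Q_{\theta r}$ and that $p_1=Du(t_1,x_1)$ satisfies $|p_1-c|\ge(1-\delta)\varrho$. We claim that, for small $\delta$, there is a number $z_1$ such that
$$
|u(s,y)-p_1\cdot y-z_1|\le\varrho r/8,\qquad y\in\overline B_r(x_0).\tag{3.9}
$$

Start $\xi$ from $(t_1,x_1)$ and put $\ell=t_1-s\in[r^2/2,r^2]$. Let $\tau^*$ be the minimum of $\ell$ and the exit time from $B_{r/\theta}(x_0)$. By (3.5),
$$
|P_{\tau^*}-c|\le(1+C\delta)\varrho,\qquad|P_0-c|\ge(1-C\delta)\varrho.
$$
Thus (3.6) gives $\mathcal H\le C\sqrt\delta\,\varrho$. The last component of (3.7), together with (3.5), now gives
$$
\tilde E\sup_{\tau\le\tau^*}|(Du)_\tau-p_1|\le C(\varepsilon+\mathcal H)\le C\sqrt\delta\,\varrho.
$$
Put $\Theta=Z-p_1\cdot Y$. Use the first two components of (3.7), and apply the Burkholder–Davis–Gundy inequality to $\int(Du-p_1)\cdot d\mathcal M$. We obtain
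$$
\tilde E\sup_{\tau\le\tau^*}|Y_\tau-Y_0-\mathcal M_\tau|\le C\sqrt\delta\,r,\qquad\tilde E\sup_{\tau\le\tau^*}|\Theta_\tau-\Theta_0|\le C\sqrt\delta\,\varrho r.\tag{3.10}
$$

Fix $y\in\overline B_r(x_0)$, and put $\eta=1/40$ and $v=(y-Y_0)/\ell$. Then $|v|\le2C_1N/r$. By Lemma 2.3, the inequality $\sup_{\tau\le\ell}|\mathcal M_\tau-\tau v|\le\eta r$ holds with probability at least $\pi(N)>0$. For small $\delta$, (3.10) and Markov's inequality therefore provide a sample path on which
$$
|Y_\tau-Y_0-\tau v|\le2\eta r,\qquad|\Theta_\tau-\Theta_0|\le\eta\varrho r,\qquad\tau\le\tau^*.
$$
On this path, $|\xi_\tau-x_0|\le(1+2C_*N+2\eta)r<r/\theta$. Hence $\tau^*=\ell$.

At time $\ell$ the flow in (3.4) is the identity, so
$$
|\xi_\ell-y|\le2\eta r,\qquad|u(s,\xi_\ell)-p_1\cdot\xi_\ell-\Theta_0|\le\eta\varrho r.
$$
Since $|Du-p_1|\le2\varrho$ on $Q_r$, we get (3.9) with $z_1=\Theta_0$.

*Step 2.* Let $\Sigma$ be the set of all values $p_1$ considered in Step 1. Subtracting (3.9) for two of them, at antipodal points of $\partial B_r(x_0)$, gives $\operatorname{diam}\Sigma\le\varrho/4$.

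Normalize $c=0$ and $\varrho=1$. If $\Sigma$ is empty, the conclusion is immediate. Otherwise choose $p_1\in\Sigma$ and put $c'=\delta p_1/2$. For $p\in Du(Q_{\theta r})\setminus\Sigma$, we have $|p-c'|\le1-\delta/2$. For $p\in\Sigma$, we have $2p\cdot p_1\ge2(1-\delta)^2-1/16\ge5/4$, and so
$$
|p-c'|^2\le1-\tfrac58\delta+\tfrac14\delta^2\le1-\delta/2.
$$
Thus $Du(Q_{\theta r})\subset\overline B_{1-\delta/4}(c')$. ∎

Let $r_0^2\le t_0\wedge1$ and $r_j=\theta^jr_0$. Call $j$ *good* if $\mathcal N([t_0-r_j^2,t_0])\le N$, and let $n_J$ be the number of good indices $j<J$. The cylinders are nested and $\theta\le1-\delta/4$. Induction therefore gives
$$
\operatorname{rad}Q_{r_J}(t_0,x_0)\le\max\{K,2/\delta\}\,(1-\delta/4)^{n_J}.\tag{3.11}
$$

### 3.3. Hölder estimates for the second derivatives

**Lemma 3.4.** There is $\varepsilon_2\in(0,\varepsilon_1\wedge1]$ with the following property. Suppose that $M\ge1$, $|D^2u|\le M$ on $I\times\mathbb R^n$, and $M\varepsilon(I)\le\varepsilon_2$. For $s\in I$, the formula $\hat u(t,Y(t,x))=Z(t,x)$ defines a function on $I\times\mathbb R^n$. It satisfies $\hat u(s)=u(s)$ and
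$$
D\hat u(t,Y)=P,\qquad\hat u_t(t,Y)=F(x,Du,D^2u),\qquad|D^2\hat u(t,Y)-D^2u|\le C\varepsilon M^2.
$$
In the last inequality, $\varepsilon$ may be computed on the interval between $s$ and $t$.

*Proof.* By (3.5), $|DY-\mathrm{Id}|\le C\varepsilon M\le1/2$, so $Y(t,\cdot)$ is a diffeomorphism. Invariance of $dz-p\cdot dx$ gives $\partial_iZ=P\cdot\partial_iY$. Hence $D\hat u=P$ and $D^2\hat u=DP\,(DY)^{-1}$. The inequality now follows from (3.5).

Next, $\hat u_t=Z_t-P\cdot Y_t$ is the value of the same form on
$$
\hat\Gamma_t=\nabla\Phi_{t,s}\,\big(\Gamma_t-\dot w^kV_k(\Gamma)\big).
$$
By invariance, this value is $u_t-\dot w^kH^k=F$. ∎

**Lemma 3.5.** Let $0<\gamma\le1/4$, $M\ge1$ and $MR_\gamma r^{1-2\gamma}\le\varepsilon_2$. If $|D^2u|\le M$ on $[t_0-r^2,t_0]\times\mathbb R^n$, then
$$
[D^2u(t_0)]_\alpha\le CMr^{-\alpha}.
$$

*Proof.* Note that $Mr\le1$. Apply Lemma 3.4 with $s=t_0$. Fix $x_0$, put $p_0=Du(t_0,x_0)$, and freeze the operator as $G(X)=F(x_0,p_0,X)$.

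Let $\rho\le1$, $0\le t_0-t\le(\rho r)^2$, and $y=Y(t,x)\in B_{\rho r}(x_0)$. By (2.3), $\varepsilon=\varepsilon([t,t_0])$ satisfies $M\varepsilon\le\rho^{1/2}$. Thus $M|x-x_0|\le C\rho^{1/2}$. By (3.8) and (2.1),
$$
|Du(t,x)-p_0|\le C(M\varepsilon)^{1/2}+M|x-x_0|\le C\rho^{1/4}.
$$
Consequently,
$$
|\hat u_t-G(D^2\hat u)|(t,y)\le CM\big(|x-x_0|+|Du(t,x)-p_0|\big)+C\varepsilon M^2\le CM\rho^{1/4}.
$$
Also $|\hat u_t|+|D^2\hat u|\le CM$. Lemma 2.4 therefore applies to
$$
\frac{\hat u(t_0+r^2t,x_0+ry)-u(t_0,x_0)-rp_0\cdot y}{CMr^2}.
$$
On every ball of radius $\ell\le r$, the function $u(t_0)$ is thus within $CMr^{-\alpha}\ell^{2+\alpha}$ of a quadratic polynomial. Campanato's characterization gives the estimate at distances at most $r/2$. At larger distances, use $|D^2u|\le M$. ∎

**Theorem 3.6.** Let $t_*>0$, $\beta\in(0,1)$ and $S\ge1$. If $[Du(t)]_\beta\le S$ on $[t_*,T']$, then
$$
|D^2u(t)|_\alpha\le C(K,\beta,t_*)\,(SR_{\beta/4})^{6/\beta},\qquad t\in[3t_*,T'].
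$$

*Proof.* Write $R=R_{\beta/4}$. For $M\ge1$, define $r=r(M)\le1/M$ by $MRr^{1-\beta/2}=\varepsilon_2$.

Let $t_0$ maximize $(t-t_*)^{1/2}|D^2u(t)|_0$ on $[t_*,T']$. Suppose that the maximum exceeds $1+\sqrt T$, and put $M=2|D^2u(t_0)|_0$. Then $M\ge1$ and $r^2\le(t_0-t_*)/4$. By maximality, $|D^2u|\le M$ on $[t_0-r^2,t_0]$. Lemma 3.5 and (2.1), with $\ell=\vartheta r$, give
$$
M/2\le C\vartheta^\alpha M+CS(\vartheta r)^{\beta-1}.
$$
Fix $\vartheta$ small. Since $(1-\beta)/(1-\beta/2)\le1-\beta/2$, we obtain $M\le CS(MR)^{1-\beta/2}$. Hence $M\le C(SR)^{2/\beta}$.

In all cases, $|D^2u|\le M_1:=C(SR)^{2/\beta}$ on $[2t_*,T']$. Enlarge $C$ so that $M_1\ge1+t_*^{-1/2}$. For $t\ge3t_*$, Lemma 3.5 gives
$$
[D^2u(t)]_\alpha\le CM_1r(M_1)^{-\alpha}\le C(M_1R)^2,
$$
which proves the theorem. ∎

### 3.4. Existence

**Proposition 3.7.** For $u(0)\in C_b^\infty$, equation (3.1) has a unique smooth solution on $[0,T]$.

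*Proof.* Local existence and uniqueness are standard [19, Chapter 8]. Suppose that the maximal solution ends at $T^*\le T$.

Lemma 3.1 bounds $Du$. Since $w$ is Lipschitz, $\mathcal N(I)\le2$ for all sufficiently short $I$. Thus (3.11) bounds $[Du(t)]_\beta$ on $[T^*/4,T^*)$ for some $\beta>0$. Theorem 3.6 and (3.8) then bound $|u(t)|_{2+\alpha}$ near $T^*$.

The equation bounds $u_t$, so $D^2u$ is also Hölder continuous in time, by interpolation. Linear Schauder estimates for the differentiated equations bound all higher spatial derivatives near $T^*$. The solution therefore extends, a contradiction. ∎

## 4. Equations driven by Brownian motion

Let Assumptions 2.1 and 2.2 hold, and let $u_0$ be bounded and Lipschitz. Let $F^l$ and $u_0^l$ be mollifications at scale $1/l$, in all variables. The operators $F^l$ are concave, have the same ellipticity constants, and satisfy the growth bound of Assumption 2.1 uniformly in $l$. Denote by $u^{m,l}$ the solution given by Proposition 3.7 for $(W^m,F^l,u_0^l)$, and put
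$$
\Omega_K=\Big\{\sup_{m,l,t}|Du^{m,l}(t)|_0\le K\Big\}.
$$
By Lemmas 2.1(i) and 3.1, these events increase to an event of probability one.

We collect all the gradients into a single function of $(t,y)$:
$$
U(t,y)=\big(1_{\Omega_K}Du^{m,l}(t,x+y)\big)_{m,l\in\mathbb N,\ x\in\mathbb Q^n}.
$$

**Theorem 4.1.** For $K\ge1$ and $\mu>n+2$, there is $\beta\in(0,1/4)$ with the following property. Put $q=\mu/\beta$. For each $t_*\in(0,T)$,
$$
[U]_{2\beta,\mathscr Y^q}\le C(K,\mu,t_*)\quad\text{on }[t_*,T]\times\mathbb R^n.\tag{4.1}
$$
Consequently, $S=1+\sup_{m,l}\sup_{t\ge t_*}[Du^{m,l}(t)]_\beta$ satisfies $E[1_{\Omega_K}S^{\mu/\beta}]<\infty$.

*Proof.* The constants in Lemma 2.1(ii) do not depend on $\theta$. We can therefore choose $N$ so large that
$$
C_0e^{-c_0N/2}\le(C_1N)^{-2\mu}=\theta^{2\mu}.
$$
Take $\delta$ from Lemma 3.3, and define $\beta$ by $\theta^{4\beta}=1-\delta/4$. Let $r_0^2=t_*\wedge1$, and fix $t\ge t_*$ and $J\ge1$.

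Let $\mathcal B_J$ be the event that, for some $m$, fewer than $J/2$ indices $j<J$ are good for $W^m$ at time $t$. For such an $m$, we have $\sum_{j<J}\mathcal N^m(I_j)\ge NJ/2$. By Lemma 2.1(ii), $\mathcal B_J$ has probability at most $\theta^{2\mu J}$.

On $\Omega_K$, estimate (3.11) gives, for all $m,l,x$ simultaneously,
$$
\operatorname{rad}Q_{r_J}(t,x)\le C\theta^{2\beta J}+K1_{\mathcal B_J}.
$$
The right side has $L^q$ norm at most $C\theta^{2\beta J}$. This proves (4.1) at parabolic distances at most $r_1$. At larger distances, use $\|U\|_{\mathscr Y^q}\le K$.

For the last assertion, apply Kolmogorov's chaining argument on $[t_*,T]\times[-1,1]^n$. A parabolic grid of mesh $2^{-i}$ has at most $C2^{(n+2)i}$ neighboring pairs. Let $\Delta_i$ be the supremum of the increments over these pairs and over all components of $U$. By (4.1),
$$
\|\Delta_i\|_{L^q}\le C2^{(n+2)i/q-2\beta i}.
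$$
Each component of $U$ is continuous, so $1_{\Omega_K}S\le C+C\sum_i2^{\beta i}\Delta_i$. The series converges in $L^q$ because $q\beta>n+2$. ∎

**Theorem 4.2.** For all $K\ge1$, $1\le q<\infty$ and $s\in(0,T)$,
$$
E\Big[1_{\Omega_K}\sup_{m,l}\sup_{s\le t\le T}|u^{m,l}(t)|_{2+\alpha}^q\Big]<\infty.
$$

*Proof.* Apply Theorem 4.1 with $t_*=s/3$ and $\mu>\max\{12q,n+2\}$. On $\Omega_K$, Theorem 3.6 bounds $|D^2u^{m,l}(t)|_\alpha$ by $C(SR^*_{\beta/4})^{6/\beta}$ for $t\ge s$. Summing (3.8) bounds $|u^{m,l}|$ by $|u_0|_0+C(R^*_{1/4})^4$. Conclude by Lemma 2.1(i) and the Cauchy–Schwarz inequality. ∎

**Lemma 4.3.** Equation (1.1) has at most one classical solution.

*Proof.* Let $u,\bar u$ be classical solutions. Fix $s>0$ and put $v=u-\bar u-\sup_x(u-\bar u)(s,x)$. By interpolation, both solutions are continuous from $[s,T]$ into $C^{2+\alpha/2}$. Let $\tau_L$ be the first time $t\ge s$ at which one of their norms in this space is at least $L$, or $T$ if there is none. Put
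$$
\sigma^k=\int_0^1H^k_p(x,D\bar u+\vartheta Dv)\,d\vartheta.
$$
Before $\tau_L$, these fields are bounded and Lipschitz in $x$. The martingale part of $dv$ is $\sigma^k\cdot Dv\,dW^k$. The Itô corrections in (2.2) differ by $\frac12(\sigma^k\otimes\sigma^k):D^2v+O(|Dv|)$.

Given $\eta>0$, choose $l$ large, and let $a_\eta$ be a sufficiently fine spatial mollification of
$$
\int_0^1F^l_X(x,Du,D^2\bar u+\vartheta D^2v)\,d\vartheta.
$$
Then $a_\eta\ge\lambda\,\mathrm{Id}$, and its Lipschitz norm is at most a deterministic constant $C(L,\eta)$. Before $\tau_L$, the drift of $v$ is at most
$$
\big(a_\eta+\tfrac12\sigma^k\otimes\sigma^k\big):D^2v+C(L)|Dv|+\eta.
$$

For $\kappa>0$, apply Itô's formula to $\mathcal I(t)=\int e^{\kappa v(t,x)-\langle x\rangle}dx$ and integrate by parts. The terms $\frac12\kappa^2\sum_k(\sigma^k\cdot Dv)^2$ cancel. The drift of $\mathcal I$ is therefore at most
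$$
\int\big(-\lambda\kappa^2|Dv|^2+C\kappa|Dv|+\kappa\eta\big)e^{\kappa v-\langle x\rangle}dx\le(C+\kappa\eta)\mathcal I,
$$
where $C=C(L,\eta)$. Since $v(s)\le0$, we obtain $E\mathcal I(t\wedge\tau_L)\le Ce^{\kappa\eta T}$.

Letting $\kappa\to\infty$ gives $v(t\wedge\tau_L)\le\eta T$. Now let $\eta\to0$, $L\to\infty$ and $s\to0$, in this order. We get $u\le\bar u$, and symmetry finishes the proof. ∎

**Theorem 4.4.** Let Assumptions 2.1 and 2.2 hold, and let $u_0$ be bounded and Lipschitz. Then (1.1) has a unique classical solution $u$ on $[0,T]$. Almost surely, $u^{m,l}\to u$ locally uniformly as $m,l\to\infty$. The estimate of Theorem 4.2 also holds for $u$.

*Proof.* Only existence and convergence remain. In Steps 1 and 2 we fix $\omega$ outside a null set. Constants may depend on $\omega$ and on a positive lower bound for the times considered, but not on $m,l$.

By (3.8), the approximations have a common modulus of continuity $C|t-s|^{1/4}$ in the supremum norm on all of $[0,T]$. They are uniformly Lipschitz in $x$. By Theorem 4.2, they are bounded in $C^{2+\alpha}$ away from time zero. Interpolation then gives
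$$
|u^{m,l}(t)-u^{m,l}(s)|_2\le C|t-s|^\nu,\qquad\nu=\alpha/12.\tag{4.2}
$$
Every sequence with $m,l\to\infty$ thus has a subsequence converging locally uniformly, and with two spatial derivatives for $t>0$.

*Step 1: the limit is unique.* Let $u,u'$ be two limits. Fix $s>0$, and apply Lemma 3.4 to the approximations on a short interval $I$ starting at $s$. By Lemma 2.2, the flows converge to a limit $\Phi$. Hence $\hat u$ and $\hat u'$ are classical solutions of the same equation
$$
\hat u_t=\hat F(t,y,D\hat u,D^2\hat u),
$$
where
$$
\hat F(t,y,p,X)=F\big(\Phi^x,\Phi^p,(D_y\Phi^p+D_p\Phi^pX)(D_y\Phi^x+D_p\Phi^xX)^{-1}\big).
$$
Here $\Phi=\Phi_{s,t}$ is evaluated at $(y,p)$. The matrix argument is symmetric because the flow preserves $dp\wedge dx$.

On $\{|p|\le K+1,\ |X|\le2M\}$, this matrix is Lipschitz in $p$. As a function of $X$, it differs from the identity map by a map with Lipschitz constant $CM\sup_m\varepsilon^m(I)$. If $I$ is short, $\hat u-\hat u'$ therefore solves a linear uniformly parabolic equation with bounded coefficients and no zero-order term. The maximum principle gives
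$$
\sup(\hat u-\hat u')(t)\le\sup(u-u')(s),\qquad t\in I.
$$

Choose points $x_i$ along which $(u-u')(t,x_i)$ tends to its supremum. The second derivatives are bounded, so $D(u-u')(t,x_i)\to0$. At these points, $Y-Y'\to0$ and $Z-Z'-(u-u')\to0$. Thus $\sup(u-u')(t)\le\sup(\hat u-\hat u')(t)$.

The length of $I$ is uniform for $s$ bounded away from zero. It follows that $\sup(u-u')(t)$ is nonincreasing on $(0,T]$. It tends to zero as $t\to0$, so $u=u'$ by symmetry. The whole family therefore converges. Its limit is adapted, since $u^{m,l}(t)$ depends only on $W$ up to time $t+T2^{-m}$.

*Step 2: a local expansion.* In this step write $u$ for $u^{m,l}$ and $w$ for $W^m$. Put $\gamma=\nu/4$, and let $t-s>0$ be small.

The function $\hat u$ of Lemma 3.4 is Lipschitz in time. It is bounded in $C^{2+\alpha}$, because $D^2\hat u=DP\,(DY)^{-1}$. By interpolation,
$$
|D\hat u(t)-Du(s)|_0\le C(t-s)^{(1+\alpha)/(2+\alpha)}.
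$$
By (2.4),
$$
Y=x+w^j_{st}H^j_p+O(\varepsilon^2),\qquad P=Du(t,x)-w^j_{st}H^j_x+O(\varepsilon^2),
$$
where $\varepsilon\le C(t-s)^{1/2-\gamma}$. Insert these expressions in $P=D\hat u(t,Y)$ and expand $Du(s,\cdot)$ at $x$. The resulting expansion of $Du(t,x)-Du(s,x)$ yields
$$
g^k(t,x)=g^k(s,x)+g^{kj}(s,x)w^j_{st}+O\big((t-s)^{1/2+\nu}\big).
$$
By (4.2), $g^{kj}$ is $\nu$-Hölder continuous in time. Hence
$$
\Xi_{st}=g^k(s,x)w^k_{st}+g^{kj}(s,x)\mathbf w^{jk}_{st}
$$
satisfies $|\Xi_{st}-\Xi_{sr}-\Xi_{rt}|\le C(t-s)^{1+\nu/2}$ for $s<r<t$. The sewing lemma [10, Chapter 4] gives
$$
u(t,x)-u(s,x)=\int_s^tF^l(x,Du,D^2u)\,dr+\Xi_{st}+O\big((t-s)^{1+\nu/2}\big).\tag{4.3}
$$

*Step 3: the Itô equation.* Let $m,l\to\infty$ in (4.3), and sum over deterministic partitions whose mesh tends to zero. The processes $g^k$ and $g^{kj}$ are continuous and adapted for positive times. The sums of $g^kW^k_{st}$ therefore converge in probability to the Itô integral.

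The Stratonovich iterated integral equals the Itô iterated integral plus $\frac12\delta_{jk}(t-s)$. After localization, the sums involving Itô iterated integrals tend to zero in $L^2$, by orthogonality. The remaining sums converge to $\frac12\int g^{kk}dr$. This proves (2.2). ∎

## 5. Space-invariant equations and mean curvature flow

We now consider the class introduced in [17]:
$$
du=F(Du,D^2u)\,dt+H^k(Du)\circ dW^k_t,\qquad u(0)=u_0.\tag{5.1}
$$

**Assumption 5.1.** Each $H^k$ belongs to $C^\infty(\mathbb R^n)$. For every $K$, the operator $F$ satisfies Assumption 2.1 on $\{|p|\le K\}$, with constants depending on $K$.

**Theorem 5.1.** Let Assumption 5.1 hold, and let $u_0$ be bounded and Lipschitz. There is $\alpha>0$ such that (5.1) has a unique classical solution $u$. It is the pathwise viscosity solution of Lions and Souganidis. Moreover, $|Du|\le|Du_0|_0$ and
$$
E\sup_{s\le t\le T}|u(t)|_{2+\alpha}^q<\infty,\qquad0<s<T,\quad1\le q<\infty.
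$$
In particular, $u\in C^{2+\alpha}(\mathbb R^n;\mathscr S^q[s,T])$.

*Proof.* Put $K=1+|Du_0|_0$. Choose $\phi\in C_c^\infty(\mathbb R^n)$ with $0\le\phi\le1$ and $\phi=1$ on $B_{K+1}$. The coefficients
$$
\phi(p)F(p,X)+(1-\phi(p))\operatorname{tr}X,\qquad\phi(p)H^k(p)
$$
satisfy Assumptions 2.1 and 2.2.

For their approximations, (3.2) gives $\mathcal L(Du^{m,l})=0$. Hence $|Du^{m,l}|\le|Du_0|_0$ and $\Omega_K=\Omega$. Theorem 4.4 gives a solution of (5.1) with the stated bounds. Lemma 4.3 still applies, since its proof uses the coefficients only for bounded $p$.

For fixed $m$, stability and uniqueness of viscosity solutions show that $u^{m,l}$ converges, as $l\to\infty$, to the viscosity solution driven by $W^m$. The Lions–Souganidis solution is the limit of these solutions as $m\to\infty$ [17, 22]. By the joint convergence in Theorem 4.4, it equals $u$. ∎

A graph whose normal velocity is its mean curvature plus $\varsigma\dot W$, with $d=1$, satisfies
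$$
du=\Big(\Delta u-\frac{Du\cdot D^2u\,Du}{1+|Du|^2}\Big)dt+\varsigma\sqrt{1+|Du|^2}\circ dW_t.\tag{5.2}
$$
The operator is linear in $D^2u$, and the eigenvalues of its coefficient matrix lie in $[\langle p\rangle^{-2},1]$. Thus Theorem 5.1 applies.

**Proposition 5.2.** For every $n\ge1$, every $\varsigma\in\mathbb R$ and every bounded Lipschitz initial value, (5.2) has a unique classical solution. Almost surely, the graph is of class $C^{2+\alpha}$ at all times $t\in(0,T]$. For each $s>0$, the supremum of its second fundamental form over $[s,T]\times\mathbb R^n$ has all moments.

**Remark 5.1.** For $x$-dependent coefficients, the gradient bound is random, and we obtain moments only on the events $\Omega_K$. We do not treat coefficients depending on $u$, or $x$-dependent Hamiltonians of superlinear growth.
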